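# Infinity-harmonic functions in every dimension: a dimension-free $C^{1,\alpha}$ estimate and the sharp exponent 1/3 at critical points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $|\Delta_\infty u|\le 1$ are $C^{1,\alpha}$ in every dimension, with exponent and constant independent of the dimension. At critical points of infinity-harmonic functions we obtain the optimal exponent $1/3$. We also prove that the optimal Hölder exponent for gradients of $p$-harmonic functions in $\mathbb R^n$ tends to $1/3$ as $p\to\infty$, which settles a conjecture of Araújo, Ricarte and Teixeira.

## 1. Introduction

Let $\Delta_\infty u=\langle D^2u\,\nabla u,\nabla u\rangle$ and $n\ge2$. Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ shows that infinity-harmonic functions can be no better than $C^{1,1/3}$.

**Known results.** In the plane, Savin [S1] proved $C^1$ regularity, Evans and Savin [ESa] proved $C^{1,\alpha}$, and Xu [X] recently proved $C^{1,1/3}$; see [Q] for uniform estimates. For $n\ge3$, Evans and Smart [ESm] proved everywhere differentiability. Lindgren [Li] extended this to $C^1$ right-hand sides.

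Let $\alpha(n,p)$ be the supremum of the $\alpha\le1$ such that all $p$-harmonic functions in domains of $\mathbb R^n$ are $C^{1,\alpha}_{\rm loc}$. It is positive [U], and for $n=2$ it is known explicitly [IM]. Recent work on the $C^{p'}$ conjecture concerns the threshold $1/(p-1)$. That conjecture was proved in the plane [ATU], near $p=2$ [LL], and for large $p$ [P1]; see also [P2, P3]. Araújo, Ricarte and Teixeira [ART, §4.3] conjectured that $\liminf_{p\to\infty}\alpha(n,p)\ge1/3$.

**Theorem 1.** There are absolute constants $\alpha>0$ and $C$ with the following property. For every $n$, if $u\in C(B_1)$, $|u|\le1$, and $-1\le\Delta_\infty u\le1$ in the viscosity sense, then $\|u\|_{C^{1,\alpha}(B_{1/2})}\le C$.

**Theorem 2.** Let $n$ be arbitrary.

(a) If $u$ is infinity-harmonic in $B_1$, $|u|\le1$, $u(0)=0$ and $\nabla u(0)=0$, then
$$|\nabla u(x)|\le6|x|^{1/3}\qquad\text{for }|x|\le1/4.$$

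(b) An infinity-harmonic function on $\mathbb R^n$ with $|u|\le C(1+|x|)^\lambda$ for some $\lambda<4/3$ is affine.

**Theorem 3.** For every $n\ge2$, $\lim_{p\to\infty}\alpha(n,p)=1/3$.

Both exponents in Theorem 2 are optimal, by Aronsson's example. We do not compute $\alpha$ in Theorem 1, and we do not prove $C^{1,1/3}$ regularity at noncritical points.

I have an unverified recollection of a 2026 OpenAI manuscript announcing a $C^{1,\alpha_n}$ estimate for $\Delta_\infty u=0$, with an exponent depending on $n$. I have not been able to consult it, and no proof here relies on it. If the recollection is right, priority for $C^1$ regularity belongs to that work, and the main novelty of Theorem 1 is its independence of $n$.

**Method.** Section 2 proves two sharp gradient estimates, in the spirit of Modica [M] and Kröger [Kr]. They are equalities on Aronsson's homogeneous planar solutions [Ar]. They force a solution that touches $|x|^\lambda/\lambda$ from below to agree with it along a whole ray. Section 4 shows that the positive and negative rays form a balanced configuration on the sphere. For $1<\lambda<4/3$ this is impossible, for the convexity reason behind the diameter sphere theorem [GS]. The argument is uniform in $n$ and as $\lambda\downarrow1$, and this uniformity gives Theorem 1.

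We use the following standard facts.

- **(F1)** $p$-harmonic functions satisfy interior $C^{1,\alpha_0(n,p)}$ estimates and are smooth where $\nabla u\neq0$ [U].
- **(F2)** The Dirichlet problem for $\Delta_\infty$ is solvable and obeys the comparison principle. If $u$ is infinity-harmonic near a closed ball, the $p$-harmonic functions $u_p$ with the same boundary values converge uniformly to $u$ [BDM, J].
- **(F3)** If $\Delta_\infty u\ge0$, then $r^{-1}(\max_{\bar B_r(x)}u-u(x))$ decreases, as $r\downarrow0$, to the local Lipschitz constant of $u$ at $x$ [CEG].

Before Section 6, the constants $c,C$ do not depend on $n$ or $p$. We write $M[v]=\langle Mv,v\rangle$.

## 2. Two gradient estimates

### 2.1 The linearized operator

Let $u$ be $p$-harmonic with $n\le p<\infty$. Put
$$\epsilon=\frac1{p-1},\qquad\sigma=(n-1)\epsilon\le1.$$
Where $\rho=|\nabla u|>0$, write $\nu=\nabla u/\rho$ and $\nabla\log\rho=a\nu+b$ with $b\perp\nu$. Let $\Delta'$ be the trace of the Hessian over $\nu^\perp$. The equation is $u_{\nu\nu}+\epsilon\Delta'u=0$, and its linearization is
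$$\mathcal Lf=f_{\nu\nu}+\epsilon\Delta'f+2(1-\epsilon)\,b\cdot\nabla f .$$
It annihilates $u$, $\partial_iu$ and $x\cdot\nabla u$. If $II$ is the restriction of $D^2u/\rho$ to $\nu^\perp$, then $a=-\epsilon\operatorname{tr}II$. Hence
$$\mathcal L\rho=\rho T,\qquad T=|b|^2+\epsilon|II|^2\ge|b|^2+\frac{a^2}\sigma,\qquad \mathcal L|x|^2=2+2\sigma+4(1-\epsilon)\,x\cdot b. \tag{2.1}$$
If $\mathcal Lf=0$ and the index $i$ runs over an orthonormal basis of $\nu^\perp$, then
$$\mathcal L\,G(\rho,f)=\rho G_\rho T+D^2G[(\rho a,f_\nu)]+\epsilon\sum_iD^2G[(\rho b_i,f_i)]. \tag{2.2}$$

We first record an estimate of Cheng–Yau type (compare [KN]).

**Lemma 2.1.** If $u$ is $p$-harmonic in $B_R$ and $p\ge n$, then $|\nabla u(0)|\le2R^{-1}\sup|u|$.

*Proof.* Shrink $R$ slightly. Let $v=\text{const}\pm u>0$ and $d=(R^2-|x|^2)/2R$. By (2.1), $\mathcal L\log\rho\ge(1-\epsilon)|b|^2$. At a positive maximum of $\rho d/v$, completing the square in $b$ gives
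$$0\ge\mathcal L\log\frac{\rho d}v\ge\frac{\rho^2}{v^2}-\frac{|\nabla d|^2+2d/R}{d^2}=\frac{\rho^2}{v^2}-\frac1{d^2}.$$
So $\rho d\le v$. Choose the sign so that $\pm u(0)\le0$, and let the constant decrease to $\sup|u|$. ∎

### 2.2 The estimates

Fix $0<\beta\le\frac13$, $s\ge0$, $K>0$ and $0<\theta\le\frac1{10}$. Put $\Phi(\ell)=s+K\ell^\beta$. For $\rho>s$ define the following functions of $\rho$:
$$\ell=\Phi^{-1}(\rho),\qquad q=\beta\,\frac{\rho-s}\rho,\qquad\lambda=1+q,\qquad\kappa=\frac q\lambda,$$
$$A=(1-\theta)\kappa\ell^2,\qquad F=\lambda(1+\theta q),\qquad P=\theta q\ell .$$
Set $\ell=q=0$ for $\rho\le s$. Define
$$m(r)=\frac{r\,\Phi(r)}{\lambda(\Phi(r))},\qquad G(\rho,u)=A+F\,\frac{u^2}{\rho^2}.$$
For $s=0$ we have simply $q=\beta$ and $m(r)=Kr^\lambda/\lambda$.

A dot denotes $\rho\,\partial_\rho$. Then
$$\dot\ell=\ell/q,\qquad\dot q=\beta-q\in[0,\tfrac13],\qquad q\dot A=(2+\dot q/\lambda)A,\qquad\dot P=\theta\ell(1+\dot q).$$
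The ratio $\Lambda=\dot A/A$ satisfies $\Lambda\ge2/q\ge6$. Differentiating $q\Lambda$ gives $\dot\Lambda\ge-(\dot q/q)(\Lambda+\frac43)\ge-\Lambda^2/3$. Therefore
$$\dot A\le C\ell^2,\qquad\rho^2A_{\rho\rho}=\ddot A-\dot A\ge\tfrac12A\Lambda^2\ge c\,\ell^2/q. \tag{2.3}$$
Also $0\le\dot F\le\frac12$ and $|\ddot F|\le1$, so $\ddot F-5\dot F+6F>0$. Thus $G$ is convex in $\rho$.

Given $u$ with $u(0)=0$, write $r=|x|$, $t=x\cdot\nu$, $x^\perp=x-t\nu$, and evaluate the functions above at $\rho=|\nabla u(x)|$. On the compact set $\Sigma=\{x\in\bar B_R:\ell\ge r\}$ define
$$Q_1=G(\rho,u)-r^2,\qquad Q_2=A+\lambda^{-1}(|t|-P)_+^2-r^2 .$$
On $\Sigma$ both are $O(\ell^{2-2\beta})$ as $\ell\to0$, with a constant depending only on $K$ and the Lipschitz constant of $u$. In particular they extend continuously to all of $\Sigma$.

**Proposition 2.2.** There are absolute constants $\theta_0,c_0>0$ such that the following holds. Let $\theta\le\theta_0$ and $\delta>0$. Let $u$ be $p$-harmonic near $\bar B_R$ with $u(0)=0$. Assume:

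1. $|\nabla u|<\Phi(R)$ on $\partial B_R$;
2. $\big(r\,u/m(r)\big)^2\le r^2+\delta$ for $0<r\le R$;
3. $\sigma\le c_0\theta^3q$ at every point of $\Sigma$ where $\max(Q_1,Q_2)>\delta$.

Then $Q_1,Q_2\le\delta$ on $\Sigma$. Consequently, for $x\in B_R$:

(a) if $\hat\ell>0$, $\hat\ell\ge r$ and $G(\Phi(\hat\ell),u(x))>r^2+\delta$, then $|\nabla u(x)|<\Phi(\hat\ell)$;

(b) $|\partial_ru|\le\Phi(r)\exp\big(12\,\theta\,q(\Phi(r))+\delta/r^2\big)$.

*Proof.* By assumption 1, $\Sigma$ does not meet $\partial B_R$.

**Step 1: $Q_1\le\delta$.** With $\zeta=ru/m(r)$ and $\kappa$ evaluated at $\Phi(r)$, assumption 2 gives
$$G(\Phi(r),u)-r^2=\big(1-(1-\theta)\kappa\big)(\zeta^2-r^2)\le\delta. \tag{2.4}$$
Suppose $\max_\Sigma Q_1>\delta$. By (2.4), $\ell>r$ at the maximum point, so this point is interior to $\Sigma$. Put $z=u/\rho$ and
$$D=\rho G_\rho=\dot A+(\dot F-2F)z^2 .$$
Convexity of $G$ and (2.4) give $D>0$; if $x=0$, then $D=\dot A>0$ directly. Hence $z^2\le C\ell^2$ and $D\le C\ell^2$.

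The condition $\partial_\nu Q_1=0$ reads $t=Fz+Da/2$. Since $Q_1>0$,
$$|x^\perp|^2=r^2-t^2\le A-F(F-1)z^2-FDza. \tag{2.5}$$
By (2.1) and (2.2),
$$\mathcal LQ_1\ge D|b|^2-4|x^\perp||b|+\frac{Da^2}\sigma+4(\dot F-2F)za+2(F-1)-2\sigma .$$
Minimize in $|b|$, insert (2.5), and then minimize in $a$. Using $D\ge\dot A-2Fz^2$, we obtain
$$D\,\mathcal LQ_1\ge2(F-1)\dot A-4A-4(F-\dot F)^2\sigma z^2-2\sigma D .$$
Now $F-1\ge(1+\theta)q$ and $q\dot A\ge2A$. So the right side is at least $4\theta A-C\sigma\ell^2$, which is positive by assumption 3. This is impossible at a maximum.

**Step 2: $Q_2\le\delta$.** Where $\ell=r$ we have $Q_2\le0$, and where $|t|\le P$ we have $Q_2\le Q_1$. Suppose $\max_\Sigma Q_2>\delta$. The maximum is then interior. Changing the sign of $u$ if needed, we have $h:=t-P>0$ there, and $h<t\le\ell$.

Near this point $Q_2=H(\rho,f)-r^2$, where $f=x\cdot\nabla u$ and $H=A+\lambda^{-1}(f/\rho-P)^2$. Now let $D=\rho H_\rho$. Since $Q_2>0$,
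$$|x^\perp|^2\le A-\kappa h^2-2Ph .$$
Since $\kappa(P+\dot P)=P(1+\beta)/\lambda\le\frac43P$, differentiation gives
$$qD=(2+\dot q/\lambda)(A-\kappa h^2)-2\kappa h(P+\dot P)\ge2(A-\kappa h^2)-\tfrac83Ph .$$
So $qD$ is at least each of $2|x^\perp|^2$, $\frac43Ph$ and $\frac23(A-\kappa h^2)$. Treating $h\ge\ell/2$ and $h\le\ell/2$ separately, we get
$$qD\ge2|x^\perp|^2,\qquad D\ge c\,\theta\ell^2. \tag{2.6}$$

Next, $\rho^2H_{ff}=2/\lambda$ and $|\rho^2H_{\rho f}|\le C\ell$. By (2.3) and $|\ddot P|\le C\theta\ell/q$, we have $\rho^2H_{\rho\rho}\ge-C\ell^2$ if $\theta_0$ is small. Put $\gamma=x\cdot b$, so that $f_\nu=\rho(1+\gamma+ta)$. The last two terms of (2.2) then sum to at least
$$\tfrac2\lambda(1+\gamma)^2-C\ell|a||1+\gamma|-C\ell^2(a^2+\epsilon|b|^2).$$
We have the identity $\frac2\lambda(1+\gamma)^2-2-4\gamma=\frac2\lambda(\gamma-q)^2-2q$. Its square term absorbs the errors that are linear in $\gamma-q$. Since $a^2+\epsilon|b|^2\le\sigma T$, we get
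$$0\ge\mathcal LQ_2\ge(D-C\sigma\ell^2)T-2q-C\ell|a|-C\sigma .$$
With (2.1), (2.6) and assumption 3, this gives
$$\Big(1-\frac\theta4\Big)D|b|^2+c\,\theta\,\frac{\ell^2a^2}\sigma\le2q+\frac{C\sigma}\theta\le2q\Big(1+\frac\theta4\Big). \tag{2.7}$$
In particular $\ell^2|a|\le C\sqrt{c_0}\,P$.

Because $t_\nu=1+\gamma$, the condition $\partial_\nu Q_2=0$ reads $h(1+\gamma)/\lambda=h+P+O(\ell^2|a|)$. For small $c_0$ the right side is at least $h+P/2$, so $\gamma\ge q(1+\theta/2)$. By (2.6),
$$D|b|^2\ge D\gamma^2/|x^\perp|^2\ge2q(1+\theta).$$
This contradicts (2.7).

**Step 3: consequences.** Statement (a) follows from $Q_1\le\delta$, (2.4) and the convexity of $G$ in $\rho$. At $x=0$ use instead that $A$ is increasing.

Statement (b) is trivial if $\ell\le r$. Otherwise put $Y=\ell^2/r^2$. Since $d\log\Phi/d\log\ell=q$ is nondecreasing, $\rho\le\Phi(r)Y^{q/2}$. From $Q_2\le\delta$ and $\sqrt w\le(1+w)/2$,
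$$|t|/r\le1+\tfrac q2\big(1-(1-3\theta)Y\big)+\delta/r^2 .$$
Therefore
$$|\partial_ru|=\rho|t|/r\le\Phi(r)\exp\Big(\tfrac q2\big[1+\log Y-(1-3\theta)Y\big]+\delta/r^2\Big).$$
The bracket is negative for $Y\ge4$. For $Y\le4$ it is at most $12\theta$, and $q\le2q(\Phi(r))$. ∎

**Remark 2.3.** Let $u$ be infinity-harmonic and satisfy assumption 2 with $\delta/2$ in place of $\delta$. This holds, for example, if $|u|\le m(r)$. Suppose the approximants $u_p-u_p(0)$ are uniformly Lipschitz on $\bar B_R$ and satisfy assumption 1. Then they satisfy assumptions 2 and 3 for all large $p$. Indeed, $r(u_p-u_p(0))/m(r)$ converges uniformly. Also, $Q_i>\delta$ forces $\ell$, and hence $q$, to be bounded below independently of $p$.

## 3. Model solutions

In Sections 3 and 4, $k\ge4$ is a number, and
$$N=\sqrt k,\qquad q=\frac1{k-1},\qquad\lambda=1+q=kq,\qquad\Theta=\frac\pi N .$$
Constants do not depend on $k$.

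Fix a unit vector $e$ and $0\le\mu\le\frac1{10}$, and let $g(\psi)=(1+\mu)\cos\psi-\mu$. For unit vectors $\omega\perp e$ and $\ell>0$ put
$$\mathbf n=e\cos\tfrac\psi N-\omega\sin\tfrac\psi N,\qquad\mathbf t=e\sin\tfrac\psi N+\omega\cos\tfrac\psi N,$$
$$X(\ell,\psi,\omega)=\ell\Big(g\,\mathbf n-\frac{g'}N\,\mathbf t\Big),\qquad V(X)=\frac{\ell^\lambda g}\lambda .$$
If $\mu=0$, we take $0\le\psi\le\pi$ and write $U$ or $U_e$ for $V$. This is Aronsson's planar solution of degree $\lambda$, rotated about the axis $e$. If $\mu>0$, we let $\psi$ run from $0$ to the first zero of $g$.

With $J=\mu g+g'^2/\lambda$, one computes
$$X_\psi=\ell\Big(\frac{g'}\lambda\mathbf n+\frac\mu N\mathbf t\Big),\qquad X\wedge X_\psi=\frac{\ell^2J}N .$$
So the polar angle of $X$ increases strictly with $\psi$, and $V$ is a well-defined $\lambda$-homogeneous function on a cone about $e$. The cone of $U$ has half-angle $\pi-\Theta$. Differentiating in $\ell$ and $\psi$ gives
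$$\nabla V=\ell^q\mathbf n,\qquad D^2V\,\mathbf n=\frac{\ell^{q-1}}J\Big(q\mu\,\mathbf n-\frac{g'}N\mathbf t\Big),\qquad D^2V[\mathbf t]=-\frac{\ell^{q-1}g}J. \tag{3.1}$$

**The case $\mu>0$.** Here $c\mu\le J\le2$ and $X\cdot\omega\ge\ell\mu\psi/2N$. The pair $(\ell,\psi\omega)$ is a smooth coordinate system, so $V$ is smooth across the axis. The remaining eigenvalues of $D^2V$ equal $\nabla V\cdot\omega/(X\cdot\omega)\ge-2\ell^{q-1}/\mu$. Thus
$$V_{\mathbf n\mathbf n}+\epsilon\Delta'V\ge\ell^{q-1}\big(q\mu/2-C\sigma/\mu\big). \tag{3.2}$$

**The case $\mu=0$.** Here $\Delta_\infty U=0$ for $0<\psi<\pi$. By (3.1),
$$\nabla U\cdot\nabla=-\frac{\lambda\ell^{q-1}}{\sin\psi}\partial_\psi,\qquad(D^2U\,\nabla U)\cdot\nabla=\frac{\lambda^2\ell^{2q-2}}{\sin^2\psi}\Big(\cot\psi\,\partial_\psi+\frac\ell\lambda\partial_\ell\Big).$$
So the linearization of $\Delta_\infty$ at $U$ is a heat operator with no $\omega$-derivatives:
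$$\mathcal L_0=(\nabla U\cdot\nabla)^2+(D^2U\,\nabla U)\cdot\nabla=\frac{\lambda^2\ell^{2q-2}}{\sin^2\psi}\Big(\partial_\psi^2+\frac\ell\lambda\partial_\ell\Big). \tag{3.3}$$
At $\ell=1$ we have $|X|^2=1/k+\lambda^{-1}\cos^2\psi=1-\lambda^{-1}\sin^2\psi$. Taylor's formula then gives
$$\tfrac13q\sin^4\psi\le|X|^{2\lambda}-\cos^2\psi\le Cq\sin^4\psi, \tag{3.4}$$
where the upper bound is asserted for $\sin^2\psi\le\frac12$.

**Uniformity in $k$ and $n$.** We use the stretched coordinates $t=x\cdot e$, $y=N(x-te)$, as in [ESa]. By the formulas above, $t$, $|y|$ and $k(V-t)$ are analytic functions of $(\ell,\psi,\mu,1/k)$, up to and including $1/k=0$. For $\mu=0$, the map $(\ell,\psi)\mapsto(t,|y|)$ is injective with Jacobian $\ell\sin^2\psi/\lambda$, and $|y|>0$ when $\psi>0$. This has two consequences.

- **(U1)** On compact subsets of $\{\ell>0,\ 0<\psi<\pi\}$, the functions $\ell,\psi,\omega$ and $k(U-t)$ have derivatives of each order in $(t,y)$ that are bounded in operator norm, uniformly in $k$ and $n$.
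- **(U2)** The $(t,y)$-gradient of $k(U-t)$ is $\big(k(\ell^q\cos\frac\psi N-1),\,-\ell^qN\sin\frac\psi N\,\omega\big)$. It is uniformly bounded for $\ell$ in compact subsets of $(0,\infty)$, including on the axis.

## 4. Rigidity

Consider a sequence of $p_j$-harmonic functions $u_j$ on balls $B_{R_j}\subset\mathbb R^{n_j}$, with $R_j\to\infty$, $p_j<\infty$ and $u_j(0)=0$. Let $k_j$ be numbers with
$$\liminf k_j>4,\qquad\sigma_j/q_j\to0 .$$
Both $k_j$ and $n_j$ may be unbounded. We drop the index $j$, and $o(\cdot)$ refers to $j\to\infty$. Assume that for every $M>1$ and $\eta>0$ the following hold for all large $j$.

- **(H1)** For all unit vectors $e$ and $0\le r_1\le r_2\le M$,
$$|u(r_2e)-u(r_1e)|\le(r_2^\lambda-r_1^\lambda)/\lambda+\eta q .$$
- **(H2)** If $1/M\le\ell\le M$, $|x|\le\ell$ and $\ell^2/k+\lambda\ell^{-2q}u(x)^2\ge|x|^2+\eta q$, then $|\nabla u(x)|\le\ell^q+\eta q$.

**Proposition 4.1.** There is no sequence of unit vectors $e$ with $u(e)=1/\lambda+o(q)$.

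Call a sequence of unit vectors $e$ *positive* if $u(re)=r^\lambda/\lambda+o(q)$ uniformly for bounded $r$. Call it *negative* if it is positive for $-u(-\,\cdot)$, which satisfies the same hypotheses.

The hypotheses, and the property of being positive or negative, survive the rescaling $u\mapsto c^{-\lambda}u(c\,\cdot)$ for fixed $c$. By a diagonal argument they also survive when $c=c_j\to0$ slowly enough. We call such a rescaling, combined with passing to a subsequence, *zooming*.

Suppose $u(r_0e)=r_0^\lambda/\lambda+o(q)$ with $r_0$ in a compact subset of $(0,\infty)$. By (H1), the same holds for all $r\le r_0$. So $e$ becomes positive after zooming.

**Lemma 4.2.** If $e$ is positive, then $u\ge U_e-o(q)$ at $X(\ell,\psi,\omega)$, uniformly for $0\le\psi\le\pi$, all $\omega$, and $\ell$ in compact subsets of $(0,\infty)$.

*Proof.* By scaling take $\ell=1$. Fix $\eta\in(0,1)$. Put $\varphi=\psi+\eta/100$ and $d(\psi)=k\,(U-u)(X(1,\psi,\omega))$. Then $d(0)=o(1)$. We claim that $d<\eta\varphi$ on $[0,\pi]$ for large $j$.

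At a first point of equality, $\lambda u=\cos\psi-q\eta\varphi$. Let $w=\eta/\varphi\le100$, and define $\hat\ell\in[1,e^{100}]$ by $\hat\ell^q=1+qw$. Then $\hat\ell^2\ge1+2w+w^2$ and $\hat\ell^{-2q}\ge1-2qw$. Using $\sin^2\psi\ge\psi^2\cos\psi$, we find
$$\frac{\hat\ell^2}k+\lambda\hat\ell^{-2q}u^2-|X|^2\ge\frac1k\Big[w^2+2w\big(\sin^2\psi-\varphi^2(\cos\psi)_+\big)\Big]\ge\frac{\eta^2}k\Big(\frac1{16}-\frac1{25}\Big).$$
By (H2), $|\nabla u|\le1+qw+o(q)$ there. Since $|X_\psi|=-U_\psi=\lambda^{-1}\sin\psi$, it follows that
$$d'\le\eta\,\frac{\sin\psi}\varphi+o(1)<\eta .$$
This is impossible at a first point of equality. ∎

**Lemma 4.3.** If $e$ is positive and $e'$ is negative, then $e\cdot e'\ge\cos\Theta-o(1/k)$.

*Proof.* We may assume that the angle between $e$ and $e'$ is at least $\Theta$. Then the ray through $-e'$ contains a point $X=X(1,\psi,\omega)$. Lemma 4.2 gives $|X|^\lambda+\cos\psi\le o(q)$, so $\psi\to\pi$ by (3.4). Hence
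$$e'=-X/|X|=e\cos\Theta-\omega\sin\Theta+o(1/N),$$
and the angle is $\Theta+o(1/N)$. ∎

We will use the following observation twice. If $v$ is smooth, $\nabla v\ne0$, and $v$ is a strict subsolution of the $p$-Laplace equation, then $u-v$ has no interior minimum. Indeed, by (F1), $u$ would be smooth near such a point.

**Lemma 4.4.** Let $e$ be positive. Suppose $u\le U_e+o(q)$ at $X(1,\psi_*,\omega_*)$, where $\psi_*\in[1.2,2]$. Then, after zooming, there is a negative
$$e'=e\cos\Theta-\omega_*\sin\Theta+o(1/N).$$

*Proof.* Fix a small $\tau>0$. On the region
$$1\le\psi\le\pi-\tau,\qquad|\log\ell|\le30,\qquad|\omega-\omega_*|\le\tau,$$
consider $v=U+\eta\chi/k$, where
$$\chi=\psi^2-1-\tfrac1{100}\log^2\ell-9\tau^{-2}|\omega-\omega_*|^2 .$$
By (3.3), $\mathcal L_0\chi\ge c$.

Any function $v=t+\phi(t,y)/k$ satisfies $k\Delta_\infty v=D^2\phi[(1+\phi_t/k,\nabla_y\phi)]$ and $\|D^2v\|\le\|D^2\phi\|$. So (U1) gives
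$$k\Delta_\infty v\ge c\eta-C_\tau\eta^2,\qquad\epsilon|\Delta'v|\le C_\tau\sigma=o(q).$$
Fix $\eta=\eta(\tau)\le\tau$ small. Then $|\nabla v|$ is comparable to $1$, and $v$ is a strict subsolution for large $j$.

At the given point, $u-v\le-c\eta q$. On every face of the region except $\psi=\pi-\tau$ we have $\chi\le0$, so $u-v\ge-o(q)$ there by Lemma 4.2. Hence $u\le U+9\eta/k$ at some point of the face $\psi=\pi-\tau$.

Now let $\tau\to0$ slowly. We obtain points $x=X(\ell,\psi,\omega)$ with $|\log\ell|\le30$, $\psi\to\pi$ and $\omega-\omega_*\to0$. By (3.4) and (H1), $u(x)=-|x|^\lambda/\lambda+o(q)$. Take $e'=-x/|x|$. ∎

**Lemma 4.5.** Let $e$ be positive, let $\omega_0\perp e$ be a sequence of unit vectors, and fix $\tau\in(0,1)$. After zooming, there is a negative
$$e'=e\cos\Theta-\omega\sin\Theta+o(1/N)\qquad\text{with }\ \omega\cdot\omega_0\ge-\tau .$$

*Proof.* Define
$$c_*=\inf_{0<\ell_0<1}\ \liminf_{j\to\infty}\ \min\Big\{\frac{u-U_e}{q\ell^\lambda}:\ \ell_0\le\ell\le4,\ \ 1.2\le\psi\le2,\ \ \omega\cdot\omega_0\ge-\tau\Big\}.$$
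By Lemma 4.2, $c_*\ge0$. If $c_*=0$, choose a diagonal subsequence and rescale the minimum points to $\ell=1$. Lemma 4.4 then gives the result. We show that $c_*>0$ is impossible.

*Tilting the axis.* Let $\tilde e=e\cos(\eta/N)+\omega_0\sin(\eta/N)$ and $\tilde U=U_{\tilde e}$, with parameters $\tilde\ell,\tilde\psi$. In stretched coordinates this rotation is $I+O(\eta)$, and it changes $kt$ by $\eta\,y\cdot\omega_0+O(\eta^2)$. By (U2) and homogeneity, $|\tilde U-U_e|\le C\eta q\tilde\ell^\lambda$ for $\tilde\psi\le1.9$. The derivative of $U_e$ in the polar angle is $-\ell^\lambda\sin\psi/N$, so (U1) gives
$$k(\tilde U-U_e)=\ell^\lambda\big(\eta\sin\psi\ \omega\cdot\omega_0+O(\eta^2)\big)\qquad\text{for }1.3\le\tilde\psi\le1.9 .$$
Use this formula and Lemma 4.2 where $\omega\cdot\omega_0\le-\tau$, and use $c_*>0$ elsewhere. For a small fixed $\eta$, every fixed $\ell_0>0$, and large $j$, we obtain on $\ell_0/2\le\tilde\ell\le2$:
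$$u\ge\tilde U+c\tau\eta\,q\tilde\ell^\lambda\quad(1.3\le\tilde\psi\le1.9),\qquad u\ge\tilde U-C\eta\,q\tilde\ell^\lambda\quad(\tilde\psi\le1.9). \tag{4.1}$$

*A subsolution of lower degree.* Fix $\mu>0$ much smaller than $\tau\eta$. Let $V$ be the model with axis $\tilde e$, parameter $\mu$, and $k$ replaced by $(1+\mu)k$. Its degree $\lambda'$ satisfies $\lambda-\lambda'\ge\mu q/2$. By (3.2), it is a strict subsolution for large $j$. Denote its parameters by $\ell',\psi'$, and consider its domain restricted to $\ell_0\le\ell'\le1$.

By analytic dependence on the parameters and (U2), $|V-\tilde U|\le C\mu q$ on $\ell'=1$. Using homogeneity and (4.1), we check the three parts of the boundary.

- On the lateral boundary, $V=0<u$.
- On $\ell'=1$ we have $u\ge V$ where $\psi'\ge1.4$. Elsewhere on $\ell'=1$ we have $V\ge\frac1{10}$ and $u\ge V-C\eta q$. So $u\ge(1-q)V$ there, since $\eta$ is small.
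- On $\ell'=\ell_0$ we have $u\ge V-Cq\ell_0(1+|\log\ell_0|)$.

Therefore $u\ge(1-q)V-Cq\ell_0(1+|\log\ell_0|)$ throughout the domain. Take $r=\exp(-10/\mu)$ and $\ell_0<r$. Then
$$(1-q)V(r\tilde e)\ge(1-q)(1+5q)\,r^\lambda/\lambda\ge(1+2q)\,r^\lambda/\lambda .$$
For small fixed $\ell_0$, this contradicts the bound $u(r\tilde e)\le r^\lambda/\lambda+o(q)$ from (H1). ∎

*Proof of Proposition 4.1.* Suppose there is such a sequence. After zooming it becomes a positive sequence $e_0$.

Let $e$ be positive or negative, and let $f$ be a unit vector at angle $O(1/N)$ from $e$. Apply Lemma 4.5 to $u$ or to $-u(-\,\cdot)$, with $\omega_0$ pointing from $e$ towards $f$. We obtain a sequence $e'$ of the opposite sign, at angle $\Theta+o(1/N)$ from $e$, with
$$e'\cdot f\le\cos\Theta\,(e\cdot f)+C\tau/k .$$
Use this three times:

1. With $(e,f)=(e_0,e_0)$, get a negative $e_1$ with $e_1\cdot e_0\le\cos\Theta+C\tau/k$.
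2. With $(e,f)=(e_1,e_0)$, get a positive $e_2$ with $e_2\cdot e_0\le\cos^2\Theta+C\tau/k$.
3. With $(e,f)=(e_0,e_2)$, get a negative $e_3$ with $e_3\cdot e_2\le\cos^3\Theta+C\tau/k$.

Lemma 4.3, applied to $e_2$ and $e_3$, now gives $k\cos\Theta\sin^2\Theta\le C\tau$. Since $\Theta=\pi/\sqrt k$ and $\liminf k>4$, the left side is bounded below by a positive constant. Taking $\tau$ small gives a contradiction. ∎

## 5. Proofs of Theorems 1 and 2

### 5.1 Verifying (H1) and (H2)

Let $q_j\in(0,\frac13)$ be numbers. Suppose Proposition 2.2 applies to $u_j$ with $R_j\to\infty$, $\theta_j\to0$ and $\delta_j=(q_j/j)^4$. Suppose also that, locally uniformly in $\ell>0$ and for each $M$,
$$\Phi(\ell)=\ell^{q_j}+o(q_j),\qquad q(\Phi(\ell))=q_j+o(q_j),\qquad\int_0^M|\Phi(\ell)-\ell^{q_j}|\,d\ell=o(q_j). \tag{5.1}$$
Then (H1) and (H2) hold with $k_j=1+1/q_j$. Indeed, (H2) follows from (a). For (H1), integrate (b) over $r\ge q_j/j$; for smaller $r$, assumption 2 gives $|u_j|=o(q_j)$.

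### 5.2 Proof of Theorem 1

**Step 1: decay of the slope.** Let $u$ be infinity-harmonic in $B_2$, with $|u|\le1$ and $u(0)=0$. Let $S$ be its local Lipschitz constant at $0$. We claim that, for an absolute $\beta>0$,
$$|u(x)|\le S|x|+16|x|^{1+\beta}\qquad\text{in }B_1. \tag{5.2}$$
By Lemma 2.1, the approximants $u_p$ on $B_{3/2}$ satisfy $|\nabla u_p|\le4$ in $\bar B_1$. In particular $|u|\le4|x|$ there.

If the claim is false, there are counterexamples, in arbitrary dimensions, with $\beta=\beta_j\to0$. For each one, choose $s>S$ such that (5.2) still fails with $s$ in place of $S$. The function $m$ increases with $K$ and satisfies
$$r(s+\tfrac12Kr^\beta)\le m(r)\le r(s+Kr^\beta).$$
Let $K$ be the least constant for which $|u|\le m(|x|)$ on $\bar B_1$. Then $K>16$. By (F3), $|u|\le s|x|$ near $0$, so equality $|u|=m$ holds at some radius $r_0>0$. There $Kr_0^\beta\le8$, and hence $r_0\le2^{-1/\beta}\to0$.

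Replace $u$ by $\pm u(r_0x)/(r_0\Phi(r_0))$ on the ball of radius $R=1/r_0$. The rescaled parameters satisfy $s+K=1$. With $q_j=\beta K\to0$, we have
$$\Phi(\ell)=1+q_j\,\frac{\ell^\beta-1}\beta,\qquad u(e)=m(1)=\frac1{1+q_j}$$
for some unit vector $e$. So (5.1) holds. Assumption 1 holds for the approximants, because $|\nabla u_p|\le4<K$ before rescaling.

By Remark 2.3 and §5.1, approximants with sufficiently large $p_j$ contradict Proposition 4.1. This proves (5.2).

**Step 2: affine approximation.** Let $r\le1/4$. Apply (F3) with radius $\sqrt r-r$ at points of $B_r$, and use (5.2). This shows that $u$ is $L$-Lipschitz on $\bar B_r$, with $L=S+Cr^{\beta/2}$.

By (F3) there are unit vectors $e_\pm$ with $\pm u(\pm re_\pm)\ge Sr$. Use the inequality $|x-re|\le r-e\cdot x+|x|^2/2r$. For $|x|\le r^{1+\beta/4}$ we get
$$Le_+\cdot x-Cr^{1+\beta/2}\le u(x)\le Le_-\cdot x+Cr^{1+\beta/2}.$$
Applying this at $x$ and at $-x$ shows that the two linear functions differ by at most $Cr^{1+\beta/2}$ on this ball. Thus, on each ball $B_\varrho$, $u$ is within $C\varrho^{1+\alpha_1}$ of an affine function, where $\alpha_1=\beta/(4+\beta)$.

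**Step 3: bounded right-hand side.** Let $u$ be as in Theorem 1, and put $v(x,z)=u(x)+z$. If $\varphi$ touches $v$ from above, then $\varphi_z=1$, and we claim $\Delta_\infty\varphi\ge-1$. When $\xi=\nabla_x\varphi\ne0$, restrict $\varphi-z$ to the graph $z=z_0+\xi\cdot(x-x_0)/|\xi|^2$ and use it as a test function for $u$. When $\xi=0$, use $\varphi_{zz}\ge0$.

Hence $\Delta_\infty e^\varphi=e^{3\varphi}(\Delta_\infty\varphi+|\nabla\varphi|^4)\ge0$. So $e^v$ is infinity-subharmonic, and likewise $e^{-v}$. By (F3), $v$ has an absolute interior Lipschitz bound.

On a small ball of radius $r$, normalize $v$ to vanish at the centre. The subsolution $e^v-1$ and the supersolution $1-e^{-v}$ are both within $Cr^2$ of $v$. By (F2), so is the infinity-harmonic function with the boundary values of $v$. By Step 2, on the concentric ball of radius $\varrho=r^{3/2}$, the function $v$ is within
$$Cr(\varrho/r)^{1+\alpha_1}+Cr^2\le C\varrho^{1+\alpha_1/3}$$
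of an affine function. Comparing these affine functions on dyadic balls and on overlapping balls gives the $C^{1,\alpha_1/3}$ estimate. No dimensional constant enters. ∎

### 5.3 A Liouville lemma

Call an entire $p$-harmonic function $u$, with $p\le\infty$, *extremal of degree $\lambda$* if $|u|\le|x|^\lambda/\lambda$ everywhere and $u(e)=1/\lambda$ for some unit vector $e$. Put $q=\lambda-1$, and set $\sigma=0$ when $p=\infty$.

For such a function take $s=0$, $K=1$ and $q<\beta\le\frac13$. By Lemma 2.1, assumption 1 holds for all large $R$. If $p=\infty$, it holds for the approximants on $B_{2R}$. Moreover,
$$\Big(\frac{r\,u}{m(r)}\Big)^2-r^2\le r^2\Big(\exp\big(2(\beta-q)(1-\log r)\big)-1\Big)\le C(\beta-q). \tag{5.3}$$

**Lemma 5.1.** There is no sequence of extremal functions with $q_j>0$, $\limsup q_j<1/3$ and $\sigma_j/q_j\to0$. In particular, there is no extremal infinity-harmonic function of degree $\lambda\in(1,4/3)$.

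*Proof.* Choose $\theta_j\to0$ with $\sigma_j\le c_0\theta_j^3q_j$, and put $\beta_j=q_j+c\,\delta_j$. By (5.3), and Remark 2.3 if $p=\infty$, §5.1 applies. This contradicts Proposition 4.1. ∎

Extremal functions arise from the classical device of Pólya peaks. Let $f$ be continuous on $[0,\infty)$ with $\limsup_{\tau\to\infty}f(\tau)/\tau=0$. Given $\eta>0$, choose a very large $T$ with $f(T)\ge-\eta T/4$, and maximize $f(\tau)-\eta|\tau-T|$. The maximum point satisfies $\tau_\eta\ge1/\eta$ and
$$f(\tau)\le f(\tau_\eta)+\eta|\tau-\tau_\eta|\qquad\text{for all }\tau\ge0 .$$

Now let $u(0)=0$ and $M(r)=\sup_{B_r}|u|$. Suppose $\lambda=\liminf_{r\to0}\log M(r)/\log r$ lies in $(0,\infty)$. Apply the above to $f(\tau)=\log M(e^{-\tau})+\lambda\tau$. We get radii $r_j\to0$ with
$$M(rr_j)\le(1+o(1))\,r^\lambda M(r_j)\quad\text{locally uniformly in }r>0 .$$
A subsequence of $\pm u(r_jx)/(\lambda M(r_j))$ then converges to an extremal function of degree $\lambda$. The same argument works at infinity, with $\lambda=\limsup_{r\to\infty}\log M(r)/\log r$.

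### 5.4 Proof of Theorem 2

(b) Normalize $u(0)=0$. By Lemma 5.1, the order of growth of $u$ is at most $1$. The rescaled Theorem 1 gives $[\nabla u]_{C^\alpha(B_{R/2})}\le CM(R)/R^{1+\alpha}\to0$.

(a) By Theorem 1, the order of vanishing of $u$ at $0$ exceeds $1$. By Lemma 5.1 it is at least $4/3$. Fix $\beta<1/3$, $\lambda=1+\beta$, $s=0$ and $R=1/4$. Then $u=o(|x|^\lambda)$ at $0$.

Let $K$ be the least number that is at least $3\cdot4^\beta$ and satisfies $|u|\le K|x|^\lambda/\lambda$ on $\bar B_R$. The approximants on $B_{0.95}$ satisfy $|\nabla u_p|<3\le\Phi(R)$ on $\bar B_R$. Apply Proposition 2.2, let $p\to\infty$, and then let $\delta,\theta\to0$. Statement (b) and the bound $Q_1\le\delta$ give
$$|\partial_ru|\le Kr^\beta,\qquad|\nabla u|\le K\big(r\sqrt{\lambda/\beta}\,\big)^\beta .$$
If $K>3\cdot4^\beta$, then $|u|=K|x|^\lambda/\lambda$ at some $x\ne0$. The radial bound forces equality along the whole segment $[0,x]$, which contradicts $u=o(|x|^\lambda)$. So $K=3\cdot4^\beta$. Letting $\beta\to1/3$ gives $|\nabla u|\le3(8r)^{1/3}=6r^{1/3}$. ∎

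## 6. Proof of Theorem 3

From now on $n$ is fixed, and constants may depend on it. Lemma 5.1 leaves open the degrees $1+O(1/p)$. We exclude them by a separate compactness argument.

**Lemma 6.1.** There is no sequence of extremal $p$-harmonic functions with $p\to\infty$ and $0<q\le C\sigma$.

*Proof.* Suppose there is. For $y\perp e$ put
$$\phi(t,y)=\frac{u(te+\sqrt\epsilon\,y)-t}\epsilon .$$
Where $\nabla u\neq0$, the equation becomes
$$\Delta_y\phi+\epsilon\phi_{tt}+D^2\phi[Z]=0,\qquad Z=\frac{\sqrt{1-\epsilon}\;(1+\epsilon\phi_t,\nabla_y\phi)}{\sqrt{(1+\epsilon\phi_t)^2+\epsilon|\nabla_y\phi|^2}}. \tag{6.1}$$
For bounded $D\phi$ we have $\nabla u\ne0$ and $Z=(1,\nabla_y\phi)+o(1)$.

**Step 1: $\phi$ is bounded near $0$.** Apply Proposition 2.2 with $s=0$, $K=1$, $\theta=\theta_0$, and $\beta$ a large fixed multiple of $\sigma$. By (5.3) we may take $\delta=C\epsilon$. For $(t,y)$ in a bounded set, the condition in (a) holds with $\hat\ell=C(1+|\phi|)$. Hence $|\nabla u|\le\hat\ell^\beta\le1+C\epsilon(1+|\phi|)$. Along a segment with direction $(1,v)$, this gives
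$$\frac{d\phi}{dt}\le C(1+|\phi|)(1+\epsilon|v|^2)+\frac{|v|^2}2. \tag{6.2}$$
Since $\phi(1,0)\ge-C$, Gronwall's inequality gives $\phi\ge-M$ on $\{|t|\le\frac12,\ |y|\le1\}$.

On the cylinder $-1/\Lambda\le t\le\frac12$, $|y|\le1$, consider
$$\chi=1+(M+1)\big(2e^{-\Lambda t}-2-5|y|^2\big).$$
Then $\phi-\chi=-1$ at the origin. For large $\Lambda$ we have $\phi-\chi\ge0$ on $t=\frac12$ and on $|y|=1$. At an interior minimum of $\phi-\chi$ we would have $e^{-\Lambda t}\ge\frac12$. The operator (6.1) applied to $\chi$ would then be at least $\Lambda^2-C-o(1)$, which is impossible for a large fixed $\Lambda$.

So $\phi\le C$ at some point with $t=-1/\Lambda$. By (6.2), $\phi$ is uniformly bounded in a fixed ball about $0$. In that ball, writing $x-x'=(T,z)$, we get
$$\phi(x)-\phi(x')\le CT+|z|^2/T\qquad\text{for }T>0. \tag{6.3}$$

**Step 2: equicontinuity.** Fix a small $\mu>0$, and put $d_1=c\mu^3$. For a much smaller $\tau>0$ define
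$$d=|z|^2+\mu(2\tau-T),\qquad W=3\mu+\frac\mu{100}\log\frac d{\mu\tau}$$
on the set $\{T\le\tau+|z|^2/2\mu,\ d\le d_1\}$. There $d\ge\mu\tau+|z|^2/2$. For $x_0$ near $0$, consider
$$\phi(x)-\phi(x')-W(x-x')-M'|x-x_0|^2,$$
where the fixed constant $M'$ keeps positive maxima away from the edge of the ball.

This function is nonpositive on $T=\tau+|z|^2/2\mu$, by (6.3). It is nonpositive on $d=d_1$ if $\tau$ is small. Suppose it has a positive interior maximum. There both gradients are bounded independently of $p$, and $\nabla_y\phi=\mu z/(50d)+O(1)$ at both points.

Test the second derivative in the direction $(Z,-Z')$, and in the diagonal directions $(E,E)$ for the remaining terms of (6.1). The derivative of $d$ along $Z+Z'$ is at most $-\mu$. Adding the inequalities gives
$$0\le D^2W[Z+Z']+C/d+o(1)\le-\frac{\mu^3}{200\,d^2}+\frac Cd+o(1),$$
which is false for $d\le d_1$.

Thus $\phi(x_0)-\phi(x_0-(T,z))\le4\mu$ whenever $|T|\le\tau$, $|z|^2\le\mu\tau$ and $p$ is large. So a subsequence converges uniformly near $0$ to a continuous viscosity solution $\bar\phi$ of
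$$\Delta_y\bar\phi+D^2\bar\phi[(1,\nabla_y\bar\phi)]=0. \tag{6.4}$$

**Step 3: $\bar\phi$ is $C^1$.** We use the Ishii–Lions method [IL, CIL]. Let $\varpi$ be a modulus of continuity for $\bar\phi$ in $y$, and let $g$ be increasing and concave with $g(0)=0$. Suppose
$$\bar\phi(x)-\bar\phi(x')-g(|x-x'|)-M'|x-x_0|^2$$
has a positive maximum over pairs with $t=t'$, attained at distance $r$. Impose the constraint by the penalty $(t-t')^2/\eta$ with $\eta\to0$. The $y$-gradients $v,v'$ of the test functions satisfy $|v-v'|^2\le C\varpi(r)$.

Apply the theorem on sums. Pair $(1,v)$ with $(1,v')$. Pair the vectors of an orthonormal basis in $y$ with their reflections across $(y-y')^\perp$. The penalty contributes nothing in these directions, and we obtain
$$g(r)\le\varpi(r),\qquad|g''(r)|\le C\big(1+g'(r)^2+\varpi(r)g'(r)/r\big). \tag{6.5}$$
This is impossible for $g=L\sqrt r$ with $L$ large, so we may take $\varpi(r)=C\sqrt r$ on a smaller ball. It is then impossible for $g=L(2r-r^{5/4})$ with $L$ large. So $\bar\phi$ is Lipschitz in $y$, and (6.4) is uniformly elliptic.

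Repeat the argument without the constraint $t=t'$. Let $S$ be the matrix with columns $(1,v)$ and $(0,e_i)$, and define $S'$ likewise from $v'$. Both now have bounded norm and bounded inverse. Choose an orthonormal basis $f_i$ with $f_1$ parallel to $S'^{-1}(x-x')$. Use the pairs $(Sf_1,-S'f_1)$, and $(Sf_i,S'f_i)$ for $i>1$. This gives (6.5) again, with $\varpi$ now a modulus in all variables. So $\bar\phi$ is Lipschitz.

A Lipschitz viscosity solution of a uniformly elliptic equation $a^{ij}(D\phi)\phi_{ij}=0$ with smooth coefficients is $C^1$ [Tr].

**Step 4: contradiction.** We use Savin's small perturbation theorem [S2] in the following form. Let $a^{ij}(\xi)$ be continuous and nonnegative definite, and uniformly elliptic and $C^2$ for $|\xi|\le1$. Then there is $\eta_0>0$, depending only on these bounds and $n$, such that any viscosity solution of $a^{ij}(Dw)w_{ij}=0$ in $B_1$ with $|w|\le\eta_0$ has $|Dw(0)|\le1$.

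Let $\xi_0=D\bar\phi(0)$. For a small fixed $r$ and large $p$, the function $w=\phi(rx)/r-\xi_0\cdot x$ satisfies $|w|\le\eta_0$. It solves the equation obtained from (6.1) by multiplying by $|\nabla u|^2$ and shifting the gradient by $\xi_0$. This equation meets the hypotheses uniformly in $p$.

So $D\phi(0)$ is bounded, and $\partial_eu(0)=1+O(\epsilon)$. But $|u|\le|x|^\lambda$ with $\lambda>1$ forces $\nabla u(0)=0$. ∎

*Proof of Theorem 3.* For fixed $p$, let $\Omega(r)$ be the supremum of $\sup_{B_r}|u|$ over all $p$-harmonic $u$ in $B_1$ with $|u|\le1$, $u(0)=0$ and $\nabla u(0)=0$. Put
$$\lambda_p=\liminf_{r\to0}\frac{\log\Omega(r)}{\log r}.$$
By (F1), $\lambda_p>1$. If $\lambda_p$ is finite, take Pólya peaks $r_j$ of $\Omega$ and rescale functions that nearly attain $\Omega(r_j)$. This produces an extremal $p$-harmonic function of degree $\lambda_p$. Along a subsequence, $\sigma/(\lambda_p-1)$ either tends to $0$ or is bounded below. Lemmas 5.1 and 6.1 therefore give
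$$\liminf_{p\to\infty}\lambda_p\ge4/3 .$$

The passage from critical points to all points is standard (compare [ATU]). Let $0<\alpha<\min(1,\lambda_p-1)$, and choose $r_1<\frac12$ with $\Omega(r_1)\le r_1^{1+\alpha}/2$. By $C^1$ compactness, there is $\eta>0$ such that $|u|\le1$, $u(0)=0$ and $|\nabla u(0)|\le\eta$ imply $\sup_{B_{r_1}}|u|\le r_1^{1+\alpha}$.

Iterate this on $u_i=r_1^{-i(1+\alpha)}u(r_1^i\,\cdot)$ as long as $|\nabla u_i(0)|\le\eta$. If the iteration stops, then (F1) and Schauder theory bound that $u_i$ in $C^2$ on a fixed ball about $0$. In either case,
$$|u(x)-\nabla u(0)\cdot x|\le C(n,p,\alpha)\,|x|^{1+\alpha}.$$
This applies at every centre, so $\alpha(n,p)\ge\min(1,\lambda_p-1)$.

Finally, planar solutions are also solutions in $\mathbb R^n$. By [IM], for $p>2$,
$$\alpha(n,p)\le\alpha(2,p)=\frac16\Big(1+\frac1{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\,\Big),$$
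and the right side tends to $1/3$. ∎
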